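\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\rad}{\mathfrak{r}}
\newcommand{\Hom}{\op{Hom}}
\newcommand{\Ext}{\op{Ext}}
\newcommand{\MTM}{\op{MTM}}
\newcommand{\MTS}{\op{MTS}}
\newcommand{\pf}{\noindent{\bfseries Proof.} }
\newcommand{\done}{\hfill $\Box$\par\medskip}

\newtheorem{thm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{subsection}

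\begin{document}

\title{A Goldman-Millson theorem for irregular connections
and holonomic $\cD$-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the deformations of a semisimple flat connection which
preserve its formal type at infinity are parametrized by a quadratic
cone. The base may have any dimension, the boundary any singularities,
and the connection may be irregular. The result holds for all
semisimple holonomic $\cD$-modules, and follows from a description of
the relevant category of modules by a quiver with quadratic relations.
We construct obstruction spaces for this problem and bound their
twistor weights. We also show that cubic obstructions can appear if
the formal type is left free at finitely many points.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the singularities of moduli spaces of algebraic
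flat connections on a smooth quasi-projective complex variety $U$. Our
goal is to show that, once the behavior at infinity is suitably fixed,
all obstructions to deforming a semisimple connection occur at second
order. We put no restriction on the poles at infinity.

The model for such a statement is the theorem of Goldman and Millson
\cite{gm}, extended to all semisimple representations by Simpson
\cite{sim92}. It says that the representation scheme of the
fundamental group of a compact K\"ahler manifold is a quadratic cone
near each semisimple point. On open varieties one expects only a
weighted homogeneous singularity. This was proven for representations
with finite image by Kapovich and Millson \cite{km}, and in the
$\ell$-adic setting by Pridham \cite{pri}. The weights come from a
mixed Hodge structure on the deformation ring \cite{es,lef}, or, for a
general local system, from the mixed twistor structure constructed by
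Bakker, Brunebarbe and Tsimerman \cite{bbt}. To recover a quadratic
cone one has to prescribe boundary data, as Foth \cite{foth} did for
unitary connections.

In characteristic zero these results concern local systems, that is,
connections with regular singularities. For irregular connections the
natural boundary datum is the formal type. On curves, fixing it leads
to the symplectic wild character varieties \cite{boalch}. In higher
dimension, moduli of irregular connections and of Stokes data were
constructed by Pantev and To\"en \cite{pt} and by Porta and Teyssier
\cite{pot}. As far as we know, it has remained open whether the
Goldman-Millson theorem has a counterpart in this setting.

To formulate one, write $U = X - D$, where $X$ is smooth, connected
and projective and $D$ is an arbitrary, possibly empty, divisor. Let
$j : U \to X$ be the inclusion. The {\bfseries formal type} of a
holonomic $\cD_U$-module $M$ at a closed point $x \in X$ is the
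$\widehat{\cO}_{X,x}$-module with connection
\[
\widehat{M}_x := \widehat{\cO}_{X,x}\otimes_{\cO_{X,x}} (j_*M)_x .
\]
A deformation $M_A$ of $M$ over a local Artin $\CC$-algebra $A$ has
{\bfseries constant formal type} if $(\widehat{M_A})_x$ is a trivial
deformation of $\widehat{M}_x$ for every $x \in X$. When $M$ is a flat
vector bundle this is a condition only at the points of $D$. It does
not fix the Stokes data. We prove the following

\begin{thm} \label{thm:main}
Let $M$ be a semisimple algebraic holonomic $\cD_U$-module, and let $T
\subset \Ext^1(M,M)$ be the space of first order deformations with
constant formal type. Then there is a closed subscheme $C \subset T$,
defined by homogeneous quadratic equations, whose completion at the
origin is the versal deformation space of $M$ with constant formal
type.
\end{thm}

\noindent
In particular, a first order deformation of this kind which extends to
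second order extends to all orders. Note that we need neither normal
crossings nor a good formal structure along $D$, and that the support
of $M$ may be singular.

We deduce Theorem~\ref{thm:main} from a categorical statement,
Theorem~\ref{theo:quadratic}. The modules with prescribed simple
factors which have the same formal types as their semisimplifications
form an abelian category, and this is the category of nilpotent
modules over a quadratic algebra. The proof rests on finding
obstruction spaces which are smaller than the usual ones in the sense
of weights. The group $\Ext^i(M,M)$ has weights $\geq i$, and classes
of high weight in $\Ext^2$ leave room for equations of high degree. In
Section~\ref{ssec:obstruction} we assemble the formal endomorphisms of
$M$ into an object of the heart of a constructible $t$-structure on
holonomic complexes. Its cohomology groups $\sT^i$ control our
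problem. In Theorem~\ref{theo:purity} we show that $\sT^i$ has weights
$\leq i$, and that $\sT^1$ is pure of weight one. An obstruction of
order $k$ then has weight $k$ and lies in a space of weights $\leq 2$.

The weights are supplied by Mochizuki's mixed twistor $\cD$-modules
\cite{wild,mtm}, which are also used in \cite{bbt}. Reading the
degrees of relations from weights is a familiar method, see
\cite{hain,km,pri}, and the idea of grading a category by lifting its
projective objects to a mixed category comes from \cite{bgs}.

It is tempting to fix the formal type only at the smooth points of
$D$. For local systems this gives the usual relative character
variety, in which one prescribes a conjugacy class for each component
of $D$. In Section~\ref{sec:regular} we show that this is not enough.

\begin{thm} \label{thm:example}
There are a rational surface $X$, a strict normal crossings divisor
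$D$, and a semisimple local system of rank three on $X - D$, whose
versal deformation space with fixed conjugacy classes around the
components of $D$ is not a quadratic cone.
\end{thm}

\section{Moduli of $\cD$-modules with fixed formal type}

In this section we prove Theorem~\ref{thm:main}. We first restate it
in terms of an associative algebra, then construct the obstruction
spaces, and then reduce the theorem to a weight estimate, which is
proven last. All $\cD$-modules are algebraic left modules, all points
are closed, and $n = \dim X$.

\subsection{Families with constant formal type}

Since $j$ is affine, the functor $N \mapsto \widehat{N}_x$ is exact.
The spaces $\Hom(\widehat{N}_x,\widehat{N}'_x)$ of horizontal maps are
finite dimensional, see \eqref{eq:hom} and Lemma~\ref{lem:stalks}
below. We call a short exact sequence of holonomic $\cD_U$-modules
{\bfseries formally split} if it splits after completion at every $x
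\in X$.

Fix pairwise non-isomorphic simple holonomic $\cD_U$-modules $L_1,
\ldots, L_s$ and set $L = \oplus_a L_a$. We write $N^{ss}$ for the
semisimplification of $N$.

\begin{defi}
The category $\cC$ consists of all holonomic $\cD_U$-modules $N$ with
composition factors among the $L_a$, such that $\widehat{N}_x \cong
(\widehat{N^{ss}})_x$ for every $x \in X$.
\end{defi}

\begin{lemma} \label{lem:abelian}
Let $0 \to N' \to N \to N'' \to 0$ be exact. Then $N \in \cC$ if and
only if $N', N'' \in \cC$ and the sequence is formally split.
\end{lemma}
\pf The ``if'' part is clear. For the converse fix $x$ and put $h(N) =
\dim \Hom(\widehat{L}_x,\widehat{N}_x)$. By left exactness
\[
h(N) \leq h(N') + h(N'') \leq h(N^{\prime ss}) + h(N^{\prime\prime ss})
= h(N^{ss}).
\]
We claim that if $N$ has factors among the $L_a$ and $h(N) =
h(N^{ss})$, then $\widehat{N}_x \cong (\widehat{N^{ss}})_x$ and every
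such sequence splits at $x$. We may assume $N', N'' \neq 0$. All the
inequalities are equalities, so by induction on the length the claim
holds for $N'$ and $N''$. In particular $\widehat{N}''_x$ is a direct
summand of a power of $\widehat{L}_x$. Moreover
$\Hom(\widehat{L}_x,\widehat{N}_x) \to
\Hom(\widehat{L}_x,\widehat{N}''_x)$ is onto. Hence the sequence
splits at $x$, which gives the claim and the lemma. \done

Thus $\cC$ is an abelian category of finite length, closed under
subquotients, and $\Ext^1_{\cC}$ is the space of formally split
classes in $\Ext^1$. It is finite dimensional. By
\cite[IV.4]{gabriel}, $\cC$ is equivalent to the category of finite
dimensional continuous modules over an algebra $\Lambda$ which is
complete with respect to its radical $\rad$, with $\Lambda/\rad =
\CC^s$ and $\dim \rad/\rad^2 < \infty$. Put $G_i =
\rad^i/\rad^{i+1}$.

\begin{theo} \label{theo:quadratic}
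The algebra $\Lambda$ is isomorphic to the completion of the quadratic
algebra
\[
Q := T_{G_0}(G_1)\big/\left(\ker\left[ G_1\otimes_{G_0} G_1 \to
G_2\right]\right),
\]
where $T_{G_0}(G_1)$ is the tensor algebra of the bimodule $G_1$.
\end{theo}

\noindent
This implies the following more precise form of
Theorem~\ref{thm:main}.

\begin{cor}
In the setting of Theorem~\ref{thm:main} there is an
$\op{Aut}(M)$-invariant quadratic cone $C \subset T$ with the
following property. Functorially in $A$, the groupoid of deformations
of $M$ over $A$ with constant formal type is equivalent to the
quotient groupoid of the set of $A$-points of $C$ centered at $0$ by
the group of $A$-points of $\op{Aut}(M)$ centered at $1$.
\end{cor}
\pf Take for the $L_a$ the simple summands of $M$. A deformation $M_A$
with constant formal type belongs to $\cC$. Conversely, if $M_A \in
\cC$, then $(\widehat{M_A})_x \to \widehat{M}_x$ has a horizontal
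section by Lemma~\ref{lem:abelian}. The induced map $A\otimes
\widehat{M}_x \to (\widehat{M_A})_x$ is an isomorphism by flatness.

An object $M_A$ with an $A$-action and with reduction $M$ is flat over
$A$ exactly when its length is $\dim A$ times that of $M$. So our
groupoid is that of the flat deformations of the semisimple
$\Lambda$-module $W$ corresponding to $M$. As a $G_0\otimes A$-module
such a deformation is $W\otimes A$. By Theorem~\ref{theo:quadratic}
the remaining datum is an element of
\[
\Hom_{G_0\text{-}G_0}\left(G_1,\op{End}_{\CC} W\right)\otimes
\mathfrak{m}_A = \Ext^1_{\cC}(M,M)\otimes \mathfrak{m}_A = T\otimes
\mathfrak{m}_A
\]
satisfying the relations of $Q$. These are homogeneous quadrics on
$T$, and they define $C$. Isomorphisms of deformations are given by
the $G_0\otimes A$-linear automorphisms of $W\otimes A$ which reduce
to the identity. \done

\subsection{The obstruction spaces} \label{ssec:obstruction}

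Let $\sD$ be the bounded derived category of $\cD_X$-modules with
holonomic cohomology, and let $\DD$ be the duality functor. For a
divisor $H$ we write $K(*H)$ and $K(!H) = \DD((\DD K)(*H))$ for the
two extensions of $K_{|X-H}$ to $X$. Both are exact functors on
modules. We write $K_H$ for the cone of $K(!H) \to K$. For $K, K' \in
\sD$ and $x \in X$ set
\[
\begin{split}
\cH(K,K') & := \DD K\otimes^{L}_{\cO_X} K'[-n], \\
H^i(X,K) & := \Hom_{\sD}(\cO_X[-n],K[i]), \\
\sigma_x K & := R\Hom_{\cD_{X,x}}\bigl(\cO_{X,x},
\widehat{\cO}_{X,x}\otimes K_x\bigr)[n].
\end{split}
\]
We call the formal de Rham complex $\sigma_x K$ the {\bfseries stalk}
of $K$ at $x$. By \cite[Proposition~2.6.14]{htt} we have
\begin{equation} \label{eq:hom}
\begin{split}
H^i(X,\cH(K,K')) & = \Ext^i(K,K'), \\
\sigma_x\cH(K,K') & = R\Hom_{\cD_{X,x}}\bigl(K_x,
\widehat{\cO}_{X,x}\otimes K'_x\bigr).
\end{split}
\end{equation}

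\begin{lemma} \label{lem:stalks}
\begin{itemize}
\item[(a)] Stalks have finite dimensional cohomology, and
$\sigma_x K(!H) = 0$ for $x \in H$.
\item[(b)] If $K$ is a module with $\dim \op{Supp} K \leq d$, then
its stalks lie in degrees $\geq -d$.
\item[(c)] If near $x$ the module $K$ is the direct image of a flat
bundle of rank $r$ on a smooth subvariety of dimension $d$ through
$x$, then $\sigma_x K \cong \CC^r[d]$.
\end{itemize}
\end{lemma}
\pf The module $\widehat{\cO}_{X,x}$ is the linear dual of the right
module $\CC_x\otimes_{\cO}\cD$. Applying \eqref{eq:hom} to the pair
$(\DD K,\cO_X)$ we therefore get
\begin{equation} \label{eq:stalk}
\sigma_x K = \bigl(\CC_x\otimes^L_{\cO}\DD K\bigr)^{\vee}[n].
\end{equation}
This gives (a) and (c). For (b), let $x$ lie in the support, and
choose a smooth locally closed subvariety $F$ of dimension $n-d$
meeting the support only at $x$. The derived restriction of $\DD K$ to
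$F$ lies in degrees $\leq 0$. Its cohomology modules are sums of delta
modules at $x$, whose derived fibers lie in degree $d-n$. So
$\CC_x\otimes^L \DD K$ lies in degrees $\leq d-n$. \done

Consider finitely many complexes supported on a closed set $Z \neq
\varnothing$. We say that a divisor $H$ is {\bfseries adapted} to them
if $V = Z - H$ is non-empty, smooth and connected, and on $X - H$ all
their cohomology modules are direct images of flat bundles on $V$.
Adapted divisors exist by the generic smoothness of holonomic modules.
If $d = \dim V$, then by (c) the stalks at points of $V$ in degree $k$
detect the cohomology module of degree $k+d$ on $X - H$. In particular
a complex with zero stalks is zero.

Let $\sD^{\leq k}$ and $\sD^{\geq k}$ consist of the complexes all of
whose stalks lie in degrees $\leq k$ and $\geq k$ respectively.

\begin{lemma} \label{lem:t}
The pair $(\sD^{\leq 0},\sD^{\geq 0})$ is a $t$-structure on $\sD$.
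\end{lemma}
\pf Versions of this $t$-structure appear in \cite{kashiwara} and
\cite[4.6]{saito}. We give the gluing argument \cite[1.4]{bbd}, since
we will need to repeat it for twistor modules. We use noetherian
induction on a closed set $Z$ containing the supports. Let $H$ be
adapted to the complexes at hand, and let $d = \dim (Z - H)$.

Let $A \in \sD^{\leq 0}$ and $B \in \sD^{\geq 1}$. On $X - H$ their
cohomology modules lie in degrees $\leq d$ and $\geq d+1$. Hence
$\Hom(A(!H),B) = 0$ by adjunction. By Lemma~\ref{lem:stalks}(b) we
have $B(*H) \in \sD^{\geq 1}$, so the fiber $B'$ of $B \to B(*H)$ lies
in $\sD^{\geq 1}$. By Lemma~\ref{lem:stalks}(a) we have $A_H \in
\sD^{\leq 0}$. Both are supported on $Z\cap H$, so $\Hom(A_H,B) =
\Hom(A_H,B') = 0$ by induction. Thus $\Hom(A,B) = 0$.

Next let $K$ be supported on $Z$. Apply $(*H)$ to the ordinary
truncation of $K$ in degrees $\geq d+1$. The result $B_1$ lies in
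$\sD^{\geq 1}$. Let $K'$ be the fiber of $K \to B_1$. By induction
there is a triangle $A' \to K'_H \to B_2$ supported on $Z\cap H$, with
$A' \in \sD^{\leq 0}$ and $B_2 \in \sD^{\geq 1}$. Let $A$ be the fiber
of $K' \to B_2$. It has the stalks of $K'$ off $H$ and those of $A'$
on $H$, so $A \in \sD^{\leq 0}$. The cone of $A \to K$ is an extension
of $B_1$ by $B_2$, so it lies in $\sD^{\geq 1}$. \done

From now on $\tau$ denotes truncation for this $t$-structure. The
heart contains $\cO_X[-n]$. On the heart the stalk functors are exact
and jointly faithful.

\begin{defi}
For holonomic $\cD_U$-modules $N$, $N'$ set
\[
\cS(N,N') := \tau_{\leq 0}\cH(j_*N,j_*N'), \qquad
\sT^i(N,N') := H^i(X,\cS(N,N')).
\]
\end{defi}

\noindent
By \eqref{eq:hom} the object $\cS(N,N')$ lies in the heart, and its
stalk at $x$ is $\Hom(\widehat{N}_x,\widehat{N}'_x)$.

\begin{prop} \label{prop:T}
\begin{itemize}
\item[(a)] We have $\sT^0(N,N') = \Hom(N,N')$, and $\sT^1(N,N')$ is
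the space of formally split classes in $\Ext^1(N,N')$. In particular
$\sT^1 = \Ext^1_{\cC}$ on $\cC$.
\item[(b)] A formally split exact sequence in the first variable
induces a natural long exact sequence of the groups $\sT^i$.
\end{itemize}
\end{prop}
\pf Let $K = \cH(j_*N,j_*N')$, so that $H^i(X,K) = \Ext^i(N,N')$. Let
$K^1$ be the first cohomology object of $K$ in the heart. The
truncation triangle identifies $\sT^0$ with $\Hom$ and gives an exact
sequence
\[
0 \to \sT^1(N,N') \to \Ext^1(N,N') \to \Hom(\cO_X[-n],K^1).
\]
A morphism in the heart vanishes if and only if its stalks do. The
stalk at $x$ of the image of an extension is its class in
$\Ext^1_{\cD_{X,x}}((j_*N)_x,\widehat{N}'_x)$, which vanishes exactly
when the completed extension splits. This proves (a). For (b), the
functor $\cS(\bullet,N')$ takes a formally split sequence to a short
exact sequence in the heart, as one sees on stalks. \done

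\subsection{Weights on universal extensions} \label{ssec:weights}

A mixed twistor structure \cite{sim97} is a vector bundle on
$\mathbb{P}^1$ with a finite increasing filtration $W$ by subbundles,
such that $\op{gr}^W_w$ is a sum of copies of $\cO(w)$. These objects
form a Tannakian category $\MTS$ in which morphisms are strict for
$W$. The underlying vector space is the fiber at $1 \in
\mathbb{P}^1$. We need two properties of this category.

First, $\Ext^2_{\MTS} = 0$. Indeed $\Ext^1_{\MTS}(V',V) =
H^1(\mathbb{P}^1,W_0(V^{\prime\vee}\otimes V))$ is right exact in $V$.
Second, the weight filtrations of the underlying vector spaces admit a
splitting which is functorial and compatible with tensor products.
This holds for any filtered fiber functor over a field of
characteristic zero \cite[Theorem~1.3]{ziegler}.

We use the following results of Mochizuki, taken from
\cite[Chapters~18 and 19]{wild} for pure modules and from
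\cite[Chapters~7, 11 and 14]{mtm} for mixed modules and the six
operations.

\begin{itemize}
\item[(M1)] For smooth quasi-projective $Y$ there is an abelian
category $\MTM(Y)$ of algebraic mixed twistor $\cD$-modules, with an
exact faithful functor to holonomic $\cD_Y$-modules. For a point it is
$\MTS$. Objects have a finite weight filtration, compatible with
restriction to open sets, for which morphisms are strict. Pure objects
are semisimple. Every simple holonomic module underlies a pure object
of weight $0$.
\item[(M2)] The six operations lift to the categories $D^b\MTM$,
together with their adjunctions. In particular this applies to
$(*H)$, $(!H)$, $\cH$, the direct image $a_*$ to a point, and the
tensor product with $V \in \MTS$. The last of these adds weights.
\item[(M3)] If $P \in \MTM(X)$ is pure of weight $w$, then $H^i(X,P)$
is pure of weight $w+i$.
\item[(M4)] On a dense open subset of its support a pure object is
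given by a variation of pure twistor structures, and on variations
$\cH$ is the fiberwise Hom. So if $P$, $P'$ are pure of weight $0$
and have the same irreducible support of dimension $d$, then at its
general point $\cH(P,P')$ is a pure module of weight $d$ placed in
degree $d$.
\end{itemize}

Define $\sD^{\leq 0}$ and $\sD^{\geq 0}$ in $D^b\MTM(X)$ by the stalks
of the underlying complexes. The proof of Lemma~\ref{lem:t} uses only
ordinary truncations, the functors $(*H)$ and $(!H)$, and their
adjunctions. So it applies here too, and the resulting truncation
commutes with the forgetful functor. For $N, N' \in \MTM(U)$ the
spaces $\sT^i(N,N')$ and $\Ext^i(N,N')$ of the underlying modules are
therefore mixed twistor structures, and the maps in
Proposition~\ref{prop:T} respect them. Also $\sT^i(V\otimes N,N') =
V^{\vee}\otimes \sT^i(N,N')$.

By (M2) we have, compatibly with the forgetful functors,
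\[
\Hom_{D^b\MTM(U)}(V\otimes N,N'[i]) =
\Hom_{D^b\MTS}(V,a_*\cH(j_*N,j_*N')[i]).
\]
For $i = 0$ this shows that evaluation $\Hom(N,N')\otimes N \to N'$ is
a twistor morphism, and hence so is composition of Hom spaces. For $i
= 1$, since $\Ext^2_{\MTS} = 0$, it gives the following lifting
property.
\begin{itemize}
\item[(L)] Every morphism $V \to \Ext^1(N,N')$ in $\MTS$ is the class
of the extension underlying an exact sequence $0 \to N' \to E \to
V\otimes N \to 0$ in $\MTM(U)$.
\end{itemize}

Lift each $L_a$ to a pure object of weight $0$. Then $\Hom(L,L) =
\CC^s$ has weight $0$. The Hodge theoretic input for
Theorem~\ref{theo:quadratic} is isolated in the next statement.

\begin{prop} \label{prop:reduction}
Suppose that
\begin{equation} \label{eq:purity}
\boxed{\sT^1(L,L) \text{ is pure of weight } 1, \text{ and }
\sT^2(L,L) \text{ has weights} \leq 2.}
\end{equation}
Then $\Lambda$ is isomorphic to the completion of $Q$.
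\end{prop}
\pf Let $P_k \in \cC$ correspond to the module $\Lambda/\rad^{k+1}$,
and let $Z_k = \ker(P_k \to P_{k-1})$, which corresponds to $G_k$.
Thus $P_0 = Z_0 = L$. For semisimple $S \in \cC$ the connecting map
\begin{equation} \label{eq:universal}
\Hom(Z_{k+1},S) \longrightarrow \Ext^1_{\cC}(P_k,S) = \sT^1(P_k,S)
\end{equation}
is bijective, because both sides are $\Hom_{\Lambda}(\rad^{k+1},S)$.
In other words $P_{k+1}$ is the universal extension of $P_k$ by
\begin{equation} \label{eq:Z}
Z_{k+1} = \bigoplus_a \sT^1(P_k,L_a)^{\vee}\otimes L_a .
\end{equation}
All exact sequences below lie in $\cC$, so they are formally split by
Lemma~\ref{lem:abelian}.

\medskip

\noindent
{\bfseries Step 1.} We lift the tower $\{P_k\}$ to $\MTM(U)$. If $P_k$
has been lifted, then $\sT^1(P_k,L_a) \subset \Ext^1(P_k,L_a)$ is a
morphism in $\MTS$. By (L), and by duality in $\MTS$, the universal
extension lifts, with kernel given by \eqref{eq:Z}.

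We claim that the multiplicity spaces of $Z_k$ are pure of weight
$-k$. For $k \leq 1$ this follows from \eqref{eq:purity}. Assume it
for some $k \geq 1$. Then $\sT^1(Z_k,L)$ is pure of weight $k+1$. In
the exact sequence
\[
\Hom(Z_k,L) \to \sT^1(P_{k-1},L) \to \sT^1(P_k,L) \to \sT^1(Z_k,L)
\]
the first map is onto by \eqref{eq:universal}. So the last map is
injective, and the claim for $k+1$ follows from \eqref{eq:Z}.

\medskip

\noindent
{\bfseries Step 2.} We show that $\Lambda$ is graded. The algebra
$\Lambda/\rad^{k+1} = \op{End}(P_k)^{op}$ is an algebra in $\MTS$. The
transition maps are twistor morphisms, since they are given by
\[
\op{End}(P_{k+1}) \longrightarrow \Hom(P_{k+1},P_k)
\stackrel{\sim}{\longleftarrow} \op{End}(P_k).
\]
The kernel $G_k$ of $\op{End}(P_k) \to \op{End}(P_{k-1})$ equals
$\Hom(P_k,Z_k) = \Hom(L,Z_k)$, which is pure of weight $-k$. Hence the
weight filtration of $\Lambda/\rad^{k+1}$ is its radical filtration. A
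functorial tensor splitting of the weight filtration now gives
compatible algebra isomorphisms $\Lambda/\rad^{k+1} \cong G/G_{>k}$,
where $G = \oplus_i G_i$. We use them to identify $\Lambda$ with the
completion of $G$.

\medskip

\noindent
{\bfseries Step 3.} Let $k \geq 2$ and $Y = \ker(P_k \to P_{k-2})$. We
show that $\sT^1(P_k,L)$ and $\sT^1(Y,L)$ have the same image in
$\sT^1(Z_k,L)$. Since $P_k/Z_k = P_{k-1}$ and $Y/Z_k = Z_{k-1}$, these
images are the kernels of $\partial$ and of $\op{res}\circ\,\partial$
in
\[
\sT^1(Z_k,L) \stackrel{\partial}{\longrightarrow} \sT^2(P_{k-1},L)
\stackrel{\op{res}}{\longrightarrow} \sT^2(Z_{k-1},L).
\]
The image of $\partial$ is pure of weight $k+1$. The kernel of
$\op{res}$ is a quotient of $\sT^2(P_{k-2},L)$. By \eqref{eq:purity}
the space $\sT^2(Z_i,L)$ has weights $\leq i+2$, so the long exact
sequences show that $\sT^2(P_{k-2},L)$ has weights $\leq k$. Therefore
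$\op{im}\partial \cap \ker(\op{res}) = 0$, and the two kernels agree.
By additivity the conclusion holds with $L$ replaced by any semisimple
$S \in \cC$.

\medskip

\noindent
{\bfseries Step 4.} The surjection $Q \to G$ is bijective in degrees
$\leq 2$. Suppose that it is bijective in degrees $\leq k$, where $k
\geq 2$. An extension of the semisimple module $G_k$ by a semisimple
module $S$ is determined by the action of $G_1$, so
\[
\sT^1(Z_k,S) = \Hom_{G_0}(G_1\otimes_{G_0}G_k,S).
\]
By \eqref{eq:universal} the image of $\sT^1(P_k,S)$ consists of the
maps which factor through the product $G_1\otimes_{G_0} G_k \to
G_{k+1}$.

Now $Q_{\geq k-1}/Q_{\geq k+2}$ is a module over $Q/Q_{\geq 3} =
G/G_{\geq 3}$, and hence over $\Lambda$. It is an extension of $Y =
G_{k-1}\oplus G_k$ by $S = Q_{k+1}$. Its restriction to $G_k$ is given
by the surjective product map $G_1\otimes_{G_0} G_k \to Q_{k+1}$. By
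Step~3 this map factors through $G_{k+1}$. So $Q_{k+1} \to G_{k+1}$ is
bijective, and by induction $Q = G$. \done

\subsection{The purity property}

It remains to establish \eqref{eq:purity}. We prove the bound in all
degrees.

\begin{theo} \label{theo:purity}
Let $P, P' \in \MTM(U)$ be pure of weight $0$, with simple underlying
$\cD_U$-modules. Then $\sT^i(P,P')$ has weights $\leq i$ for all $i$,
and $\sT^1(P,P')$ is pure of weight $1$.
\end{theo}
\pf As usual, $K \in D^b\MTM(X)$ is said to have weights $\leq w$ if
its ordinary cohomology modules $H^i(K)$ have weights $\leq w+i$. This
condition is stable under extensions. By (M3) it implies that
$H^i(X,K)$ has weights $\leq w+i$. So for the first assertion we must
show that $\cS(P,P')$ has weights $\leq 0$. We begin with two lemmas,
the first of which is standard.

\begin{lemma} \label{lem:shriek}
If $K$ has weights $\leq w$, then so do $K(!H)$ and $K_H$.
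\end{lemma}
\pf We may assume that $K$ is a simple object of weight $w$ which is
not supported on $H$. Then $K(!H) \to K$ is onto and its kernel is
supported on $H$. By adjunction $K(!H)$ has no non-zero quotient
supported on $H$. Its top weight quotient is semisimple, so it equals
$K$. Hence the kernel has weights $\leq w-1$. Since $K_H$ is this
kernel placed in degree $-1$, both assertions follow. \done

\begin{lemma} \label{lem:sub}
Let $S \to K$ be a morphism in $D^b\MTM(X)$, where $S$ lies in the
heart and $K$ has weights $\leq 0$. If $\sigma_x S \to H^0(\sigma_x
K)$ is injective for all $x$, then $S$ has weights $\leq 0$.
\end{lemma}
\pf Use noetherian induction on a closed set $Z$ containing both
supports. Let $H$ be adapted and $d = \dim(Z - H)$. On $X - H$ the
complex $S$ is a single module in degree $d$, and this module injects
into $H^d(K)$ by Lemma~\ref{lem:stalks}(c). Hence $S(!H)[d]$ is a
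subobject of $H^d(K)(!H)$, and $S(!H)$ has weights $\leq 0$ by
Lemma~\ref{lem:shriek}. By the same lemma and
Lemma~\ref{lem:stalks}(a), the morphism $S_H \to K_H$ satisfies our
hypotheses. It is supported on $Z\cap H$, so $S_H$ has weights $\leq
0$. Finally $S$ is an extension of $S_H$ by $S(!H)$. \done

Put $K = \cH(j_*P,j_*P')$ and $\cS = \cS(P,P')$. Let $Z$ and $Z'$ be
the closures in $X$ of the supports of $P$ and $P'$. They are
irreducible, and $K$ is supported on $Z'$. Let $d = \dim Z'$, and
choose a divisor $H \supset D$ adapted to $K$ and $j_*P'$ on $Z'$.

Since $P'$ is simple, $j_*P'$ injects into $(j_*P')(*H)$, and this
remains true after completion. So by \eqref{eq:hom} the morphism
\begin{equation} \label{eq:inject}
\cS \longrightarrow K(*H) = \cH\bigl(j_*P,(j_*P')(*H)\bigr)
\end{equation}
is injective on the degree zero cohomology of every stalk. As $K \in
\sD^{\geq 0}$, the cohomology modules of $K(*H)$ lie in degrees $\geq
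d$. Set $E = H^d(K(*H))$.

We claim that after enlarging $H$ the module $E_{|X-H}$ is pure of
weight $d$. If $Z = Z'$ this is (M4). If $Z' \not\subset Z$ we can
take $H \supset Z$, and then $E = 0$. Suppose that $Z' \subsetneq Z$.
On $X - H$ write $P' = i_*F$, with $F$ a flat bundle on $V = Z' - H$.
The projection formula gives $K = i_*(i^!\DD P\otimes_{\cO_V} F)[-d]$
there. The module $H^0(i^!\DD P)$ corresponds to the largest submodule
of $\DD P_{|X-H}$ supported on $V$. It vanishes because this
restriction is simple and has larger support. So again $E = 0$, and
the claim is proven.

Let $E_0$ be the image of $E(!H) \to E$. Since $E(!H) \cong
(\op{gr}^W_d E)(!H)$, Lemma~\ref{lem:shriek} shows that $E_0[-d]$ has
weights $\leq 0$. Consider the cone of $E_0[-d] \to K(*H)$. Its
cohomology modules are $E/E_0$ in degree $d$, with support of
dimension $\leq d-1$, and modules in degrees $\geq d+1$, with support
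of dimension $\leq d$. By Lemma~\ref{lem:stalks}(b) the cone lies in
$\sD^{\geq 1}$. Therefore \eqref{eq:inject} factors through $E_0[-d]$.
Lemma~\ref{lem:sub} applies to $\cS \to E_0[-d]$ and shows that $\cS$
has weights $\leq 0$.

For the last assertion it suffices, by Proposition~\ref{prop:T}(a), to
show that $V_0 = W_0\Ext^1(P,P')$ vanishes. By (L) its inclusion is
the class of an exact sequence $0 \to P' \to N \to V_0\otimes P \to 0$
in $\MTM(U)$. Here $N$ has weights $\leq 0$, and $P'$ injects into the
semisimple quotient $\op{gr}^W_0 N$. So the sequence splits, and $V_0
= 0$. \done

\noindent
Theorem~\ref{theo:purity} gives \eqref{eq:purity}, and so
Proposition~\ref{prop:reduction} proves Theorem~\ref{theo:quadratic}
and Theorem~\ref{thm:main}.

\section{Boundary conditions for local systems} \label{sec:regular}

In this section we compare constancy of the formal type with the
condition defining relative character varieties, and show that
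Theorem~\ref{thm:main} fails for the latter.

\subsection{Local monodromy}

Suppose that $M$ is a flat bundle with regular singularities and
monodromy $\rho_0$. Its deformations are again regular, so they
correspond to deformations $\rho$ of $\rho_0$. By \eqref{eq:stalk} the
functor $\sigma_x$ is the $*$-restriction to $x$, which commutes with
the Riemann-Hilbert correspondence \cite[Chapter~7]{htt}. Hence $M_A
\to M$ splits formally at $x$ if and only if the corresponding map of
local systems splits on $B_x - D$, where $B_x$ is a small ball. Thus
the formal type at $x$ is constant exactly when $\rho$ restricts to a
trivial deformation on $\pi_1(B_x - D)$.

At a smooth point of $D$ this fixes the conjugacy class of one matrix.
At a normal crossing it fixes the simultaneous conjugacy class of
several commuting matrices. We now show that the difference matters.

\subsection{A cubic obstruction}

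Here we prove Theorem~\ref{thm:example}. On a quadratic cone, a
tangent vector which extends to second order extends to all orders. So
it suffices to find a deformation over $R = \CC[\epsilon]/\epsilon^3$
with fixed conjugacy classes, whose first order part has no such
extension to $\CC[\epsilon]/\epsilon^4$.

\medskip

\noindent
{\bfseries The surface.} Let $B$ be the Artin group of type $D_4$. It
has commuting generators $s_1, s_2, s_3$ and a generator $s_0$
satisfying $s_0s_is_0 = s_is_0s_i$. Its pure subgroup $B'$ is the
fundamental group of the complement of the twelve hyperplanes $x_a =
\pm x_b$ in $\CC^4$, and the loop of scalars represents $z =
(s_1s_2s_3s_0)^6$, see \cite{brieskorn,deligne}.

A general plane in $\mathbb{P}^3$ meets these hyperplanes in twelve
lines. They have double and triple points, which come from the
parabolic subgroups of types $A_1\times A_1$ and $A_2$. Let $X$ be the
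blow-up of the plane at the triple points and let $D$ be the reduced
total transform of the lines. By the Zariski-Lefschetz theorem
$\pi_1(X - D) = B'/\langle z\rangle$. A loop around a line is
conjugate in $B$ to some $s_i^2$, and a loop around an exceptional
curve to some $(s_0s_i)^3$. At one of the double points the two local
loops are simultaneously conjugate to $s_1^2$ and $s_2^2$.

\medskip

\noindent
{\bfseries The deformation.} Let $e_1, e_2, e_3$ be the standard basis
of $R^3$, and let $b_1, b_2, b_3$ be the three cube roots of unity.
Put $v_0 = e_2$, $\varphi_0 = -e_1^*$, and for $i = 1,2,3$ put
\[
v_i = e_1 + \epsilon b_i e_3 - \tfrac{1}{2}\epsilon^2b_i^2e_2,
\qquad
\varphi_i = e_2^* + \epsilon b_i e_3^* -
\tfrac{1}{2}\epsilon^2b_i^2e_1^*.
\]
For $i, k \geq 1$ we have
\[
\varphi_0(v_0) = 0, \quad \varphi_0(v_i) = -1, \quad
\varphi_i(v_0) = 1, \quad
\varphi_i(v_k) = -\tfrac{1}{2}\epsilon^2(b_i-b_k)^2.
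\]
So the operators $n_i = v_i\otimes\varphi_i$ have square zero and
satisfy
\[
n_0n_in_0 = -n_0, \qquad n_in_0n_i = -n_i, \qquad
n_in_k = -\tfrac{1}{2}\epsilon^2(b_i-b_k)^2\, e_1\otimes e_2^*.
\]
Therefore $\rho(s_i) = 1 + n_i$, $0 \leq i \leq 3$, defines a
representation of $B$ over $R$. The sums $\sum b_i$, $\sum b_i^2$ and
$\sum_{i<k}(b_i-b_k)^2$ vanish, so $\rho(s_1s_2s_3) = 1 + 3e_1\otimes
e_2^*$. Hence
\[
\rho(s_1s_2s_3s_0) =
\begin{pmatrix} -2 & 3 \\ -1 & 1 \end{pmatrix}\oplus (1)
\]
has order three, and $\rho$ descends to $\pi_1(X - D)$. Its reduction
$\rho_0$ modulo $\epsilon$ is the sum of the trivial character and a
representation whose image has finite index in $SL_2(\mathbb{Z})$.
Thus $\rho_0$ is semisimple.

For each $i \geq 1$ we have $R^3 = Rv_i\oplus Rv_0\oplus
(\ker\varphi_0\cap\ker\varphi_i)$. In a corresponding basis the
matrices of $n_0$ and $n_i$ do not involve $\epsilon$. So $\rho$ is a
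trivial deformation on $\langle s_0,s_i\rangle$. By the description of
the boundary loops, the conjugacy classes around all components of $D$
are fixed.

\medskip

\noindent
{\bfseries The obstruction.} Suppose that $\rho'$ is a deformation
over $\CC[\epsilon]/\epsilon^4$ with fixed conjugacy classes, and that
$\rho' \equiv \rho$ modulo $\epsilon^2$. The operators $n'_i =
\frac{1}{2}(\rho'(s_i^2)-1)$, $i = 1,2$, commute, and each is
conjugate to $e_1\otimes e_2^*$. After conjugating $\rho'$ by a matrix
congruent to $1$ we can write
\[
n'_1 = e_1\otimes e_2^*, \qquad
n'_2 = u\,(e_1 + pe_2 + \beta e_3)\otimes
(e_2^* + qe_1^* + \beta'e_3^*),
\]
where $u$ is a unit and $p, q, \beta, \beta'$ are divisible by
$\epsilon$. Modulo $\epsilon^2$ this conjugation does not change the
differences $v_2 - v_1$ and $\varphi_2 - \varphi_1$. Hence
\[
\beta \equiv \beta' \equiv (b_2-b_1)\epsilon \pmod{\epsilon^2}.
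\]
Since $n'_2$ has trace zero, $p + q + \beta\beta' = 0$. Comparing the
coefficients of $e_1\otimes e_2^*$ and of $e_3\otimes e_2^*$ in
$n'_1n'_2 = n'_2n'_1$ gives $p = q$ and $q\beta = 0$. It follows that
\[
0 = \beta^2\beta' = (b_2-b_1)^3\epsilon^3,
\]
which is false in $\CC[\epsilon]/\epsilon^4$. This proves
Theorem~\ref{thm:example}. \done

\begin{rem}
The deformation $\rho$ has constant formal type away from the crossing
points of $D$. It is not constant at the double point used above,
because $n_1n_2$ vanishes modulo $\epsilon^2$ but not modulo
$\epsilon^3$. The boundary condition of Theorem~\ref{thm:main} imposes
the quadratic equation $\beta\beta' = 0$ there, of which the cubic
equation is a multiple.
\end{rem}

\end{document}
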